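\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfc{{\mathbf c}}
\def\bfe{{\mathbf e}}\def\bff{{\mathbf f}}\def\bfh{{\mathbf h}}
\def\bfx{{\mathbf x}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\bfgam{{\boldsymbol\gamma}}\def\bfnu{{\boldsymbol\nu}}
\def\bfmu{{\boldsymbol\mu}}\def\bfxi{{\boldsymbol\xi}}
\def\bfome{{\boldsymbol\omega}}
\def\C{{\mathbb C}}\def\F{{\mathbb F}}\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\grS{{\mathfrak S}}\def\grM{{\mathfrak M}}\def\grm{{\mathfrak m}}
\def\calJ{{\mathcal J}}\def\calM{{\mathcal M}}\def\calU{{\mathcal U}}
\def\eps{\varepsilon}\def\Gam{\Gamma}
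\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Weyl's inequality and the error term for systems of forms]
{A sharp Weyl inequality for systems of forms and the true size of the error term in Birch's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Weyl's inequality for systems of $r$ forms of degree $d$ in which the exponent does not depend on $r$. It gives the Hardy--Littlewood formula, for the smoothly weighted count on any non-singular system in $n\gg_d r$ variables, with a power saving of order $n/r$.

We also show that this order of magnitude is the truth. For non-singular systems of $r\ge 2$ quadratic forms in $n\ge 16r$ variables the best possible saving lies between $n/(r+1)-9$ and $n/(r+1)$. In particular the square-root cancellation familiar from a single quadric fails for systems. The obstruction consists of points of the minor arcs at which every variable of a diagonal system lies on a major arc of its own.
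\end{abstract}

\maketitle

\section{Introduction}

Let $\bff=(f_1,\ldots,f_r)$ be a system of forms of degree $d\geq 2$ in $\bfx=(x_1,\ldots,x_n)$, with integer coefficients. Fix a smooth function $w$ supported in $[-\frac12,\frac12]^n$. For $P\geq 2$ and $\bfnu\in\Z^r$ we study the counting function
\[
N_w(P;\bfnu)=\sum_{\bfx\in\Z^n,\ \bff(\bfx)=\bfnu}w(\bfx/P).
\]
The circle method predicts that
\begin{equation}\label{HL}
N_w(P;\bfnu)=\grS(\bfnu)\calJ_w(P^{-d}\bfnu)P^{n-rd}+O(P^{n-rd-\delta})
\end{equation}
for some $\delta>0$, uniformly in $\bfnu$. The singular series $\grS$ and the singular integral $\calJ_w$ are defined in Section 3. One would like to know how many variables are needed for \eqref{HL}, and how large $\delta$ can be.

Birch \cite{Bir62} established a formula of this shape when his singular locus $V^*$ has codimension greater than $r(r+1)(d-1)2^{d-1}$. Dietmann \cite{Die15} and Schindler \cite{Sch15} showed that it is enough to impose this condition on the singular loci of the forms $f_\bfb=b_1f_1+\ldots+b_rf_r$ with $\bfb\in\Z^r\setminus\{0\}$. Rydin Myerson obtained conditions that are linear in $r$, for non-singular systems of quadratic and cubic forms \cite{RM18,RM19} and for systems of higher degree in general position \cite{RM17}. In \cite{RM17} he also announced that general position can be dispensed with at the cost of more variables. Kim and Yeon \cite{KY26} have now reached $n\geq 4r+1$ for non-singular systems of quadratic forms, and Diao and Wurzinger \cite{DW26} have removed the factor $d-1$ when $r=1$.

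These works concentrate on the number of variables. Our main concern is the size of $\delta$. For one non-singular quadratic form there is square-root cancellation, and $\delta=n/2+O(1)$ is admissible. It is tempting to expect the same for systems, since the threshold $n>4r$ of Kim and Yeon is the one suggested by square-root cancellation. We show that this expectation is false, and we find what replaces it.

Put
\[
K=n-\max_{\bfb\in\C^r\setminus\{0\}}\dim\Sing(f_\bfb),\qquad \kappa=\frac{K}{(d-1)2^{d-1}},
\]
where $\Sing(g)$ is the affine variety $\nabla g=0$. We call $\bff$ non-singular if its Jacobian matrix has rank $r$ at every non-zero complex zero of $\bff$. In that case $K\geq n-r+1$. Indeed, if $b_1\neq 0$, say, then Euler's identity shows that $\Sing(f_\bfb)$ meets $f_2=\ldots=f_r=0$ only at the origin.

\begin{theorem}\label{thm1}
Suppose that $K>(d-1)2^{d+1}r$. Then \eqref{HL} holds, uniformly in $\bfnu$, for every
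\[
\delta<\delta_0:=(\kappa-4r)\min\Bigl\{1,\frac{d}{r+1}\Bigr\}.
\]
\end{theorem}

The hypothesis is met by every non-singular system with $n\geq((d-1)2^{d+1}+1)r$, and no general position is assumed. For $d=2$ one has $\delta_0=(K-8r)/(r+1)$. A saving of order $K/r$ can also be extracted from Birch's argument, but only when $K\gg_d r^2$, and in the quadratic case with about half the constant.

The division by $r+1$ looks like a defect of Dirichlet's approximation theorem. Our second result shows that it is a feature of the problem.

\begin{theorem}\label{thm2}
Suppose that $d=2$ and $r\geq 2$, or that $d\geq 3$ and $r\geq 2d^2$. Let $n\geq (d-1)2^{d+2}r$, and put
\[
\sigma=\frac{n}{r+1}\quad(d=2),\qquad \sigma=\frac{dn}{r+2}\quad(d\geq 3).
\]
Write $E(P;\bfnu)$ for the difference between $N_w(P;\bfnu)$ and the main term in \eqref{HL}. There is a weight $w\geq0$ for which the following hold.\\
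i) There is a non-singular system $\bff$ with $\sup_{\bfnu}|E(P;\bfnu)|\gg P^{n-rd-\sigma}$ for all large $P$.\\
ii) If $n$ is even, there is a system $\bff$ with $K\geq n-2r+2$ and $E(P;0)\gg P^{n-rd-\sigma}$ for all large $P$.
\end{theorem}

Let $\delta(n,r,d)$ be the supremum of those $\delta$ for which \eqref{HL} holds, uniformly in $\bfnu$, for every non-singular system and every weight. The two theorems combine as follows.

\begin{corollary}\label{cor1}
Under the assumptions of Theorem \ref{thm2} one has
\[
\frac{n}{r+1}-9<\delta(n,r,2)\leq\frac{n}{r+1},
\]
and
\[
\frac{n}{2^{d+1}(r+1)}\leq\delta(n,r,d)\leq\frac{dn}{r+2}\qquad(d\geq 3).
\]
\end{corollary}

Thus for quadrics the optimal exponent is determined up to an absolute additive constant. For $d\geq3$ we obtain only its order of magnitude in $n$ and $r$. We have not been able to remove the exponential dependence on $d$, either from the saving or from the number of variables. We also note that for $d=2$ and $d=3$ the papers \cite{KY26} and \cite{RM19} need fewer variables than Theorem \ref{thm1} to produce some $\delta>0$.

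Theorem \ref{thm1} has the following consequence for the height zeta function, where $|\cdot|_2$ denotes the Euclidean norm.

\begin{corollary}\label{cor2}
If $K>(d-1)2^{d+1}r$, then the series $\sum|\bfx|_2^{-s}$, taken over the non-zero integer zeros of $\bff$, continues holomorphically to $\Re s>n-rd-\delta_0$, apart from at most a simple pole at $s=n-rd$.
\end{corollary}

The proof of Theorem \ref{thm1} rests on an estimate for the exponential sum
\[
S(\bfalp)=\sum_{\bfx\in\Z^n}w(\bfx/P)e(\bfalp\cdot\bff(\bfx)).
\]
The versions of Weyl's inequality in \cite{Bir62,Die15,Sch15} construct a rational approximation to $\bfalp$ out of an $r\times r$ determinant, and thereby lose a factor $r$ in the exponent. We start instead from a given approximation, and obtain for a system the same inequality as is known for one form (compare \cite[Lemma 3.3]{BP17}).

\begin{theorem}\label{thm3}
Let $\bfalp=\bfa/q+\bfbet$, where $q\geq1$, $\bfa\in\Z^r$ and $\gcd(q,a_1,\ldots,a_r)=1$, and put $Q=q(1+P^d|\bfbet|)$. Then for every $\eps>0$ one has
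\[
S(\bfalp)\ll P^{n+\eps}\Bigl(\frac1Q+\frac{Q}{P^d}\Bigr)^{\kappa}.
\]
\end{theorem}

For quadratic forms this gives $S(\bfalp)\ll P^{n-K/(r+1)+\eps}$ on the minor arcs. The non-singular systems of Theorem \ref{thm2} have points on the minor arcs with $|S(\bfalp)|\gg P^{n-n/(r+1)}$, so the exponent is sharp to within $1$. These systems are diagonal with Vandermonde coefficients, so that the coefficient of $x_j^2$ in $\bfalp\cdot\bff$ is $\pm\sum_i\alpha_i\theta_j^{i-1}$. At the point $\alpha_i=T^{-i}$ this is very close to $\pm1/(T-\theta_j)$. Each variable therefore sees a fraction with small denominator, although $\bfalp$ has no good simultaneous approximation.

The same points account for the quadratic growth in $r$ in \cite{Bir62,Die15,Sch15}. The method of those papers needs a saving $P^{-\Omega\Delta}$, with $\Omega>r+1$, at every point outside major arcs of level $P^\Delta$. For the weighted sums in our examples such a saving forces $\Omega\leq\sigma$, and hence $n\gg_d r^2$.

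Theorem \ref{thm3} is proved in Section 2. In Section 3 we combine it with the repulsion principle of Rydin Myerson \cite{RM18} to deduce Theorem \ref{thm1} and Corollary \ref{cor2}. Section 4 contains the proof of Theorem \ref{thm2} and Corollary \ref{cor1}. We write $|\cdot|$ for the maximum norm and $\Vert\cdot\Vert$ for the distance to the nearest integer vector in that norm. Implied constants may depend on $\bff$, $w$ and the small parameters $\eps$ and $\eta$. They never depend on $\bfalp$, $\bfa$, $q$ or $\bfnu$.

\section{Weyl's inequality with a given approximation}

Put $k=d-1$ and $m=kn$. We may assume that $K\geq1$. Let $\Gam_i$ be the symmetric $d$-linear form with $\Gam_i(\bfx,\ldots,\bfx)=d!f_i(\bfx)$, which has integer coefficients. For a vector $\bfb$ of length $r$ and a tuple $\bfh=(\bfh_1,\ldots,\bfh_k)$ of vectors of length $n$ we write
\[
\Gam_\bfb(\bfh)=\Bigl(\sum_{i=1}^rb_i\Gam_i(\bfe_j,\bfh_1,\ldots,\bfh_k)\Bigr)_{1\leq j\leq n},
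\]
where the $\bfe_j$ are the unit vectors. Let $\calM_\bfb$ be the variety $\Gam_\bfb(\bfh)=0$ in affine $m$-space. It is a cone, and it meets the diagonal $\bfh_1=\ldots=\bfh_k$ in a copy of $\Sing(f_\bfb)$. As in \cite{Bir62,Sch15}, the affine dimension theorem gives
\begin{equation}\label{dim}
\dim\calM_\bfb\leq m-K\qquad(\bfb\neq0)
\end{equation}
over $\C$. This is a first-order statement. By the Lefschetz principle it also holds over each $\overline{\Q}_p$, and over $\overline{\F}_p$ for all sufficiently large $p$.

We make repeated use of the following observation, whose analogue over finite fields underlies Lovett's work on analytic rank \cite{Lov19}. Let $A$ be an abelian group. A map $\Phi:(\Z^n)^k\to A$ is multi-affine with leading part $\Gam$ if $\Gam$ is additive in each $\bfh_i$, and $\Phi-\Gam$ is a sum of maps each of which is additive in a proper subset of the $\bfh_i$ and independent of the others. For $\calU\subset A$ put $\calU_0=\calU$ and $\calU_i=\calU_{i-1}-\calU_{i-1}$.

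\begin{lemma}\label{diff}
If $\Phi$ is multi-affine with leading part $\Gam$, and $E_1,\ldots,E_k\subset\Z^n$ are finite, then
\[
\sharp\Bigl\{\bfh\in\prod_iE_i:\Phi(\bfh)\in\calU\Bigr\}\leq\sharp\Bigl\{\bfh\in\prod_i(E_i-E_i):\Gam(\bfh)\in\calU_k\Bigr\}.
\]
\end{lemma}

\begin{proof}
Fix $\bfh_2,\ldots,\bfh_k$. If there is any admissible $\bfh_1$, subtract one such vector from all of them. This injects the admissible vectors into the set of $\bfh_1\in E_1-E_1$ at which the part of $\Phi$ that is additive in $\bfh_1$ lies in $\calU_1$. That part is again multi-affine with leading part $\Gam$. We repeat the argument with $\bfh_2,\ldots,\bfh_k$ in turn.
\end{proof}

Let $M(\bfalp;H,\rho)$ be the number of $\bfh\in\Z^m$ with $|\bfh|\leq H$ and $\Vert\Gam_\bfalp(\bfh)\Vert\leq\rho$, and put
\[
B(\bfalp)=P^{-m}M(\bfalp;P,P^{-1}).
\]

\begin{lemma}\label{B}
For $\bfalp,\bfalp'\in\R^r$ and $1\leq Z\leq P$ one has\\
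i) $S(\bfalp)\ll P^{n+\eps}B(\bfalp)^{1/2^k}$,\\
ii) $B(\bfalp)\ll Z^{-m}M(\bfalp;Z,Z^kP^{-d})$,\\
iii) $B(\bfalp-\bfalp')\gg B(\bfalp)B(\bfalp')$.
\end{lemma}

\begin{proof}
For fixed $C,c>0$ we first note that
\begin{equation}\label{const}
M(\bfalp;CP,C/P)\ll M(\bfalp;cP,c/P).
\end{equation}
To see this, cover the range of $\bfh$ by $O(1)$ cubes of side $cP$ and the permitted values in $(\R/\Z)^n$ by $O(1)$ cubes of side $2^{-k}c/P$. Then apply Lemma \ref{diff} to each pair of cubes.

For sums over boxes, i) is the outcome of Weyl differencing \cite[Lemmas 2.1 and 2.2]{Bir62}, and the estimate is uniform in the box. The weighted case follows on writing $w$ as the integral of $\partial_1\cdots\partial_nw$. Part ii) comes from $k$ applications of Davenport's shrinking lemma, as in \cite[Lemmas 2.3 and 2.4]{Bir62}. By \eqref{const} it is immaterial whether the inequalities defining $B(\bfalp)$ are strict.

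For iii), consider the pairs $\bfh,\bfh'$ counted by $B(\bfalp)$ and $B(\bfalp')$ respectively. Some value $\bfz$ of $\bfh'-\bfh$ occurs for $\gg P^mB(\bfalp)B(\bfalp')$ of them. For the corresponding $\bfh$ we have $\Vert\Gam_\bfalp(\bfh)-\Gam_{\bfalp'}(\bfh+\bfz)\Vert\leq2/P$. The map inside the norm is multi-affine with leading part $\Gam_{\bfalp-\bfalp'}$. Hence Lemma \ref{diff} gives
\[
M(\bfalp-\bfalp';2P,2^{k+1}/P)\gg P^mB(\bfalp)B(\bfalp'),
\]
and we conclude by \eqref{const}.
\end{proof}

The next lemma is the main step. It exploits \eqref{dim} at all places of $\Q$ together, uniformly over the pencil.

\begin{lemma}\label{count}
Let $Z\geq1$, let $\gcd(q,a_1,\ldots,a_r)=1$ and let $\bfgam\in\R^r$. Denote by $U(Z,q,\bfgam)$ the number of $\bfh\in\Z^m$ with
\[
|\bfh|\leq Z,\qquad\Gam_\bfa(\bfh)\equiv0\pmod q,\qquad|\Gam_\bfgam(\bfh)|\leq Z^k.
\]
Put $X=\min\{Z,(q(1+|\bfgam|))^{1/k}\}$. Then $U(Z,q,\bfgam)\ll Z^mX^{-K+2\eps}$ for $0<\eps<1/2$.
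\end{lemma}

\begin{proof}
Let $\ell_0=\max\{4,2^{m/\eps}\}$. We describe three situations in each of which there is an integer $\ell\geq\ell_0$ such that the vectors $\bfh$ being counted lie in at most $\ell^{m-K+\eps}$ cubes of side $2Z/\ell$, or in at most that many residue classes modulo $\ell$. The constants $\gamma_0$, $p_0$ and $j_0$ below depend only on $\bff$ and $\eps$.

Case (a): $|\bfgam|\geq\gamma_0$. Let $\bfome_0\in\R^r$ have norm $1$. By \eqref{dim}, the real points of $\calM_{\bfome_0}$ in $[-1,1]^m$ have upper box dimension at most $m-K$. So for some $\ell\geq\ell_0$, depending on $\bfome_0$, they are covered by at most $\ell^{m-K+\eps}$ open cubes of side $2/\ell$. On the rest of $[-1,1]^m$, which is compact, $|\Gam_\bfome|$ is bounded away from zero for all $\bfome$ in a neighbourhood of $\bfome_0$. Finitely many such neighbourhoods cover the unit sphere. With $\bfome=\bfgam/|\bfgam|$ we have $|\Gam_\bfome(\bfh/Z)|\leq1/|\bfgam|$. If $\gamma_0$ is large enough we therefore obtain the required cubes, with $\ell\ll1$.

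Case (b): $q$ has a prime factor $p\geq p_0$. Here $\bfa\not\equiv0\pmod p$. If $p_0$ is large, then $\calM_\bfa$ has dimension at most $m-K$ over $\overline{\F}_p$, and its degree is bounded by B\'ezout's theorem. It therefore has $O(H^{m-K})$ points in any product of $m$ subsets of $\F_p$ of size at most $H$. In particular $\bfh$ lies in $O(p^{m-K})$ classes modulo $p$, and we may take $\ell=p$ once $p_0$ is large enough. The same bound shows that
\begin{equation}\label{bigp}
U(Z,q,\bfgam)\ll Z^{m-K}\qquad\text{if }p>Z.
\end{equation}

Case (c): $p^{j_0}\mid q$ for some prime $p<p_0$. Let $\bfa_0\in\Z_p^r$ be primitive. By \eqref{dim} and a theorem of Serre \cite[Th\'eor\`eme 8]{Ser81}, the $\Z_p$-points of $\calM_{\bfa_0}$ occupy $O_{\bfa_0}(p^{i(m-K)})$ classes modulo $p^i$. Choose $\ell=p^i\geq\ell_0$ so that they occupy at most $\ell^{m-K+\eps}$ classes. The union of the remaining classes is compact, so there is a $j$ such that $\Gam_{\bfa_0}(\bfh)\not\equiv0\pmod{p^j}$ on it. The same then holds for every $\bfa\equiv\bfa_0\pmod{p^j}$. The primitive vectors form a compact set, and only finitely many primes are involved. If $j_0$ is large enough we therefore obtain the required classes, with $\ell\ll1$.

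In each case we apply Lemma \ref{diff} to every cube or class, with $A=(\Z/q\Z)^n\times\R^n$ and $\calU=\{0\}\times[-Z^k,Z^k]^n$. In cases (b) and (c) the resulting differences are divisible by $\ell$, and we divide them by $\ell$. This gives
\[
U(Z,q,\bfgam)\leq\ell^{m-K+\eps}U(Z',q',\bfgam'),\qquad Z'=2Z/\ell,
\]
where $(q',\bfgam')=(q,\bfgam/\ell^k)$ in case (a), and $(q',\bfgam')=(q/\gcd(q,\ell^k),\bfgam)$ otherwise. The vector $\bfa$ is unchanged. The quantity $X'$ belonging to the new parameters satisfies $X'\geq X/\ell$. Since $\ell^\eps\geq2^m$, it follows that
\[
Z^{-m}X^{K-2\eps}U(Z,q,\bfgam)\leq(Z')^{-m}(X')^{K-2\eps}U(Z',q',\bfgam').
\]

We carry out such steps for as long as one is available with $\ell\leq Z$. Each step keeps $Z\geq1$ and at least halves $Z$, so the process stops. It is then enough to prove the lemma for the final parameters. If none of the three cases applies to them, then $q$ and $|\bfgam|$ are bounded. If case (a) or (c) applies, then $Z<\ell\ll1$. In both events $X\ll1$ and the trivial estimate suffices. If case (b) applies, then $p>Z$ and we use \eqref{bigp}.
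\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{B} i) it suffices to show that
\begin{equation}\label{Bweyl}
B(\bfalp)\ll P^\eps\Bigl(\frac1Q+\frac Q{P^d}\Bigr)^{K/k}.
\end{equation}
Let $c>0$ be a small constant and define $Z$ by $Z^k=c\min\{Q,P^d/Q\}$. If $Z<1$ then \eqref{Bweyl} is trivial. Otherwise $1\leq Z\leq P$, because $d/2\leq k$.

Suppose that $\bfh$ is counted by $M(\bfalp;Z,Z^kP^{-d})$. Then
\[
\Vert\Gam_\bfa(\bfh)/q\Vert\leq|\Gam_\bfbet(\bfh)|+Z^kP^{-d}\ll Z^k(|\bfbet|+P^{-d})=\frac{Z^kQ}{qP^d}\leq\frac cq.
\]
For small $c$ this forces $\Gam_\bfa(\bfh)\equiv0\pmod q$ and $|\Gam_\bfbet(\bfh)|<1/2$. Hence $|\Gam_\bfbet(\bfh)|=\Vert\Gam_\bfalp(\bfh)\Vert\leq Z^kP^{-d}$, and $\bfh$ is counted by $U(Z,q,P^d\bfbet)$. As $Z\leq Q^{1/k}$, Lemma \ref{B} ii) and Lemma \ref{count} give $B(\bfalp)\ll Z^{-K+\eps}$, which is \eqref{Bweyl}.
\end{proof}

\section{Applications}

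We use the notation
\[
S_{\bfa,q}=q^{-n}\sum_{\bfx\bmod q}e(\bfa\cdot\bff(\bfx)/q),\qquad I(\bfgam)=\int_{\R^n}w(\bfxi)e(\bfgam\cdot\bff(\bfxi))\,d\bfxi.
\]
The singular series and singular integral are
\[
\grS(\bfnu)=\sum_{q=1}^\infty\sum_{\substack{\bfa\bmod q\\ \gcd(q,\bfa)=1}}S_{\bfa,q}\,e(-\bfa\cdot\bfnu/q),\qquad\calJ_w(\bfmu)=\int_{\R^r}I(\bfgam)e(-\bfgam\cdot\bfmu)\,d\bfgam.
\]
Fix a small $\eta>0$ and let $1\leq R\leq P^{1-\eta}$. The major arcs $\grM(R)\subset(\R/\Z)^r$ consist of the points $\bfa/q+\bfbet$ with $\gcd(q,\bfa)=1$ and $q(1+P^d|\bfbet|)\leq R$. We write $\grm(R)$ for their complement. For large $P$ the arcs around distinct fractions are disjoint, since $2R^2<P^d$.

\begin{lemma}\label{major}
i) If $Q=q(1+P^d|\bfbet|)\leq P^{1-\eta}$, then for every $A>0$ one has
\[
S(\bfa/q+\bfbet)=P^nS_{\bfa,q}I(P^d\bfbet)+O_A(P^{-A}).
\]
ii) Suppose that $\lambda>r+1$, that $S_{\bfa,q}\ll q^{-\lambda}$ whenever $\gcd(q,\bfa)=1$, and that $I(\bfgam)\ll(1+|\bfgam|)^{-\lambda}$. Then $\grS$ and $\calJ_w$ converge absolutely, and
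\[
E(P;\bfnu)=\int_{\grm(R)}S(\bfalp)e(-\bfalp\cdot\bfnu)\,d\bfalp+O(P^{n-rd}R^{r+1-\lambda}).
\]
\end{lemma}

\begin{proof}
Put $\bfgam=P^d\bfbet$. Poisson summation modulo $q$ expresses $P^{-n}S(\bfa/q+\bfbet)$ as a sum over $\bfc\in\Z^n$ of the integrals
\[
\int_{\R^n}w(\bfxi)e(\bfgam\cdot\bff(\bfxi))e(-P\bfc\cdot\bfxi/q)\,d\bfxi,
\]
with coefficients of modulus at most $1$. The coefficient at $\bfc=0$ is $S_{\bfa,q}$. The derivatives of order $j$ of $w(\bfxi)e(\bfgam\cdot\bff(\bfxi))$ are $O_j((1+|\bfgam|)^j)$. For $\bfc\neq0$, integration by parts therefore bounds the integral by $O_j((Q/P|\bfc|)^j)$. This proves i).

For ii) we write $N_w(P;\bfnu)$ as the integral of $S(\bfalp)e(-\bfalp\cdot\bfnu)$ over $(\R/\Z)^r$ and insert i) on $\grM(R)$. Completing the sum over $q$ and the integral over $\bfgam$ introduces an error
\[
\ll P^{n-rd}\sum_{q=1}^\infty q^{r-\lambda}\min\{1,(R/q)^{r-\lambda}\}\ll P^{n-rd}R^{r+1-\lambda}.\qedhere
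\]
\end{proof}

Next we bound the measure of the set of large values. The argument is Rydin Myerson's repulsion principle \cite{RM18}, with Lemma \ref{B} iii) and \eqref{Bweyl} in place of his auxiliary inequality.

\begin{lemma}\label{meas}
For $Y\geq1$ the set of $\bfalp\in[0,1]^r$ with $B(\bfalp)\geq Y^{-K/k}$ has measure $O(P^{-rd+\eps}Y^{4r})$.
\end{lemma}

\begin{proof}
We may assume that $Y\leq P^{d/4}$, that $\eps$ is small and that $P$ is large. Cover $[0,1]^r$ by $O((P^{2\eps}Y^2)^r)$ cubes of side $P^{-2\eps}Y^{-2}$. Let $\bfalp,\bfalp'$ be points of the set in one cube, and put $Q=1+P^d|\bfalp-\bfalp'|$. By Lemma \ref{B} iii) and \eqref{Bweyl} with $q=1$ we have
\[
Y^{-2}\ll P^\eps(Q^{-1}+QP^{-d}).
\]
Since $P^\eps QP^{-d}\leq P^{\eps-d}+P^{-\eps}Y^{-2}=o(Y^{-2})$, it follows that $Q\ll P^\eps Y^2$. Thus the set meets each cube in a piece of diameter $O(P^{\eps-d}Y^2)$. Summing over the cubes and renaming $\eps$ proves the lemma.
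\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The hypothesis says that $\kappa>4r$. Compare Theorem \ref{thm3} with Lemma \ref{major} i), first with $P=q^2$, $\bfbet=0$ and a weight of integral $1$, and then with $q=1$, $P=(1+|\bfgam|)^2$ and $\bfbet=P^{-d}\bfgam$. We obtain
\[
S_{\bfa,q}\ll q^{-\kappa+\eps},\qquad I(\bfgam)\ll(1+|\bfgam|)^{-\kappa+\eps}.
\]
Hence Lemma \ref{major} ii) applies with $\lambda=\kappa-\eps$. We take $R=P^{\Delta-\eta}$, where $\Delta=\min\{1,d/(r+1)\}$.

Let $\bfalp\in\grm(R)$. By Dirichlet's theorem there are $q\leq P^{dr/(r+1)}$ and $\bfa$ with $\gcd(q,\bfa)=1$ and $|q\bfalp-\bfa|\leq P^{-d/(r+1)}$. The associated quantity $Q$ satisfies $R<Q\leq2P^{dr/(r+1)}$. Therefore \eqref{Bweyl} gives $B(\bfalp)\leq Y_0^{-K/k}$ for large $P$, where $Y_0=P^{-\eps}R$. We divide $\grm(R)$ according to the size of $B(\bfalp)$, and apply Lemmas \ref{B} i) and \ref{meas}. After renaming $\eps$ we find that
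\[
\int_{\grm(R)}|S(\bfalp)|\,d\bfalp\ll P^{n-rd+\eps}\sum_{i\geq0}(2^iR)^{4r-\kappa}\ll P^{n-rd+\eps}R^{4r-\kappa}.
\]
Since $r+1\leq4r$, this also bounds the error term in Lemma \ref{major} ii). The theorem follows on taking $\eps$ and $\eta$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $w(\bfxi)=\phi(|\bfxi|_2)$, with $\phi$ smooth and compactly supported in $(0,\frac12)$. For $\Re s>n$ we have
\[
\int_2^\infty N_w(P;0)P^{-s-1}\,dP=\int_0^\infty\phi(u)u^{s-1}\,du\sum_{\bfx\neq0,\ \bff(\bfx)=0}|\bfx|_2^{-s}.
\]
By Theorem \ref{thm1} the left side has the stated continuation. The integral on the right is entire, and $\phi$ can be chosen so that it does not vanish at any one given point.
\end{proof}

\section{Large values on the minor arcs}

Let $d,r,n$ be as in Theorem \ref{thm2}, and put $W=2d\cdot n!$. We consider the systems
\[
f_i(\bfx)=\sum_{j=1}^nc_j\theta_j^{i-1}x_j^d\qquad(1\leq i\leq r).
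\]
For part i) we take $\theta_j=jW$ and arbitrary signs $c_j=\pm1$. For part ii) we take $\theta_j=\theta_{j+n/2}=jW$ and $c_j=1$, $c_{j+n/2}=-1$, for $1\leq j\leq n/2$. With $L_j(\bfalp)=\sum_i\alpha_i\theta_j^{i-1}$ we have
\[
\bfalp\cdot\bff(\bfx)=\sum_{j=1}^nc_jL_j(\bfalp)x_j^d.
\]
Any $r$ of the linear forms $L_j$ with distinct $\theta_j$ are linearly independent. Hence $K\geq n-2r+2$ in both cases. In the first case a non-zero zero of $\bff$ has more than $r$ non-zero coordinates, and so the system is non-singular.

We choose $w(\bfxi)=w_0(\xi_1)\cdots w_0(\xi_n)$, where $w_0\geq0$ has integral $1$. Then
\[
S(\bfalp)=\prod_{j=1}^ng(c_jL_j(\bfalp)),\qquad g(\alpha)=\sum_{x\in\Z}w_0(x/P)e(\alpha x^d).
\]

\begin{lemma}\label{tail}
If $\eta$ is small and $R=P^{1-\eta}$, then for these systems
\[
E(P;\bfnu)=\int_{\grm(R)}S(\bfalp)e(-\bfalp\cdot\bfnu)\,d\bfalp+o(P^{n-rd-\sigma}),
\]
uniformly in $\bfnu$.
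\end{lemma}

\begin{proof}
Let $D$ be the product of the positive differences of the $\theta_j$. Suppose that $\gcd(q,\bfa)=1$ and that the prime $p$ divides $q$. By Cramer's rule we have $v_p(L_j(\bfa))\leq v_p(D)$ for all but at most $2r-2$ indices $j$. Thus
\[
\prod_{j=1}^n\frac{q}{\gcd(q,L_j(\bfa))}\geq(q/D)^{n-2r+2}.
\]
In the same way $|L_j(\bfgam)|\gg|\bfgam|$ for all but at most $2r-2$ indices. We have the classical estimates
\[
q^{-1}\sum_{x\bmod q}e(bx^d/q)\ll\Bigl(\frac{q}{\gcd(q,b)}\Bigr)^{-1/d},\qquad\int w_0(\xi)e(\gamma\xi^d)\,d\xi\ll(1+|\gamma|)^{-1/d}
\]
(see \cite[Theorems 4.2 and 7.3]{Vau97}). They show that Lemma \ref{major} ii) applies with $\lambda=(n-2r+2)/d$.

It remains to check that $\lambda-r-1>\sigma$. If $d=2$, then $n\geq16r$ and
\[
\lambda-r-1=(n-4r)/2\geq3n/8>n/(r+1).
\]
If $d\geq3$, then $(d+3)r\leq n/5$ and $r\geq2d^2$, so that
\[
\lambda-r-1\geq\frac{n-(d+3)r}{d}\geq\frac{4n}{5d}>\frac{n}{2d}>\sigma.\qedhere
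\]
\end{proof}

\begin{lemma}\label{peak}
There is a constant $c>0$ with the following property. For every large $P$ there are a point $\bfalp^*$ and a complex number $\Pi$ with $|\Pi|\asymp P^{-\sigma}$, such that every $\bfalp$ with $|\bfalp-\bfalp^*|\leq cP^{-d}$ lies in $\grm(P^{1-\eta})$ and satisfies
\[
|S(\bfalp)-P^n\Pi|\leq\tfrac12P^n|\Pi|.
\]
\end{lemma}

\begin{proof}
Put $t=1$ if $d=2$ and $t=2$ if $d\geq3$. Let $X=CP^{d/(r+t)}$, where $C$ is a large constant. We choose an integer $T\in[X,2X]$ with $T\equiv1\pmod W$ for which every $T-\theta_j$ is square-free. Such a $T$ exists. Indeed, the congruence rules out the primes dividing $W$, and among the $X/W+O(1)$ candidates the other primes exclude at most
\[
\frac XW\sum_{p>n}\frac n{p^2}+O(X^{1/2}),
\]
where the sum is less than $1$. The distinct numbers among the $T-\theta_j$ are coprime to $W$. They are also coprime to one another, since every prime dividing one of their differences divides $W$.

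Set $q_j=(T-\theta_j)^t$, so that $q_j\ll P^{2/3}$, and define
\[
\alpha_i^*=i^{t-1}T^{1-t-i}\qquad(1\leq i\leq r).
\]
The expansion $(T-\theta)^{-t}=\sum_{i\geq1}i^{t-1}\theta^{i-1}T^{1-t-i}$ shows that $L_j(\bfalp^*)=1/q_j+O(T^{-r-t})$. For $|\bfalp-\bfalp^*|\leq cP^{-d}$ we therefore have
\begin{equation}\label{near}
L_j(\bfalp)=\frac1{q_j}+\beta_j,\qquad P^d\beta_j\ll c+C^{-1}.
\end{equation}
By Lemma \ref{major} i) in one variable,
\[
g(c_jL_j(\bfalp))=PG_j\int w_0(\xi)e(c_jP^d\beta_j\xi^d)\,d\xi+O(P^{-1}),\qquad G_j=\frac1{q_j}\sum_{x\bmod q_j}e\Bigl(\frac{c_jx^d}{q_j}\Bigr).
\]

If $d=2$, then $G_j$ is a normalised Gauss sum to an odd modulus, and $|G_j|=q_j^{-1/2}$. If $d\geq3$, write $u=T-\theta_j$ and $x=y+uz$ with $0\le y,z<u$. The sum over $z$ vanishes unless $u\mid dy^{d-1}$. As $u$ is square-free and coprime to $d$, this means that $y=0$. So $G_j=1/u$, and again $|G_j|=q_j^{-1/2}$. Hence $\Pi=G_1\cdots G_n$ satisfies $|\Pi|\asymp T^{-tn/2}\asymp P^{-\sigma}$. If $c$ is small and $C$ is large, then each of the $n$ integrals is as close to $1$ as we please. This gives the estimate for $S(\bfalp)$.

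Suppose finally that $\bfalp\in\grM(P^{1-\eta})$. Then there are $q\leq P$ and $\bfa\in\Z^r$ with $|q\bfalp-\bfa|\leq P^{1-d}$. By \eqref{near},
\[
|q/q_j-L_j(\bfa)|\ll P^{1-d}=o(1/q_j).
\]
Thus $q_j\mid q$ for every $j$. At least $n/2$ of the $q_j$ are pairwise coprime, so $q\gg T^{n/2}\gg P^2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $R$ as in Lemma \ref{tail}, and let $\psi$ be the function on $(\R/\Z)^r$ given by
\[
\psi(\bfalp)=\prod_{i=1}^r\max\{0,1-c^{-1}P^d\Vert\alpha_i-\alpha_i^*\Vert\}.
\]
By Lemma \ref{peak} it is supported in $\grm(R)$, and
\[
\Bigl|\int_{\grm(R)}S(\bfalp)\psi(\bfalp)\,d\bfalp\Bigr|\gg P^{n-rd-\sigma}.
\]
Now $\psi$ is a translate of a function with non-negative Fourier coefficients whose sum is $1$. On expanding it in a Fourier series we deduce that
\[
\sup_\bfnu\Bigl|\int_{\grm(R)}S(\bfalp)e(-\bfalp\cdot\bfnu)\,d\bfalp\Bigr|\gg P^{n-rd-\sigma}.
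\]
Part i) now follows from Lemma \ref{tail}.

For the system in part ii) we have $S(\bfalp)=\prod_{j\leq n/2}|g(L_j(\bfalp))|^2\geq0$. Since $0\leq\psi\leq1$, we obtain $\int_{\grm(R)}S(\bfalp)\,d\bfalp\gg P^{n-rd-\sigma}$. Lemma \ref{tail} with $\bfnu=0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The upper bounds are Theorem \ref{thm2} i). For the lower bounds we insert $K\geq n-r+1$ into Theorem \ref{thm1}. When $d=2$ this gives $\delta_0\geq(n-9r+1)/(r+1)$. When $d\geq3$, the assumption on $n$ gives
\[
\kappa-4r\geq\frac{n/2-r}{(d-1)2^{d-1}}\geq\frac{n}{(d-1)2^{d+1}},
\]
and we multiply by $d/(r+1)$.
\end{proof}

\end{document}
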